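# Disjointness of rescalings of every area-preserving surface flow with non-degenerate saddles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the self-similarity problem for two classes of flows:

1. smooth area-preserving flows on closed surfaces which have fixed points, all of them non-degenerate;
2. special flows over interval exchange transformations without periodic points, under roof functions with logarithmic singularities, symmetric or not.

We show that for every such flow $\{\varphi_t\}$, every absolutely continuous ergodic measure and all non-zero real $K,L$ with $|K|\neq|L|$, the flows $\{\varphi_{Kt}\}$ and $\{\varphi_{Lt}\}$ are disjoint in the sense of Furstenberg. No Diophantine or genericity assumption is made.

## 1. Introduction

The *rescalings* of a measure preserving flow $\{\varphi_t\}_{t\in\mathbb R}$ are the flows $\{\varphi_{Kt}\}_{t\in\mathbb R}$, $K\ne0$. The *self-similarity problem*, studied systematically by Frączek and Lemańczyk [FL], asks which rescalings are isomorphic. Its strong form asks which of them have a non-trivial joining. The strong form is also what one needs for the orthogonality criterion of Kátai and Bourgain–Sarnak–Ziegler [BSZ].

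Horocycle flows are self-similar, and so are translation flows along the foliations of a pseudo-Anosov map. We prove that a smooth area-preserving flow with non-degenerate saddles never is, apart from time reversal.

**Theorem 1.1.** *Let $\{\varphi_t\}$ be a $C^\infty$ flow on a closed connected orientable surface which preserves a smooth area form. Assume that it has a fixed point and that all its fixed points are non-degenerate. Let $\mu$ be an ergodic invariant probability measure which is absolutely continuous with respect to area. Then $(\{\varphi_{Kt}\},\mu)$ and $(\{\varphi_{Lt}\},\mu)$ are disjoint for all non-zero $K,L\in\mathbb R$ with $|K|\ne|L|$.*

The theorem applies to every minimal component, mixing or not. If the area is not ergodic there, it applies to each ergodic component.

We deduce it from a result on special flows. Let $T$ be an interval exchange transformation (IET) of $d$ intervals without periodic points. Write $\|u\|$ for the distance from $u\in[0,1)$ to the set of endpoints of the exchanged intervals. Let $f$ be $C^5$ inside each interval, with $\inf f>0$ and
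$$|f^{(p)}(u)|\le C\|u\|^{-p}\quad(1\le p\le5),\qquad f^{(p)}(u)\ge C^{-1}\|u\|^{-p}-C\quad(p=2,4).\tag{1.1}$$
The special flow over $T$ under $f$, with an ergodic absolutely continuous invariant probability measure, will be called a *logarithmic flow*.

**Theorem 1.2.** *Every logarithmic flow $\{\varphi_t\}$ is disjoint from $\{\varphi_{st}\}$ for every real $s\notin\{-1,0,1\}$.*

**Corollary 1.3.** *In the setting of Theorem 1.1 the maps $\varphi_K$ and $\varphi_L$ are disjoint. If $x$ is generic for $(\varphi_1,\mu)$ and $F$ is continuous with $\int F\,d\mu=0$, then $\frac1n\sum_{i\le n}F(\varphi_ix)\mathbf u(i)\to0$ for every multiplicative function $\mathbf u$ with $|\mathbf u|\le1$.*

Linear flows on the torus show that a fixed point is needed in Theorem 1.1. The value $s=-1$ must be excluded in Theorem 1.2, because a flow over a rotation with $f(u)=f(1-u)$ is isomorphic to its inverse. We do not treat degenerate saddles, and we make no claim about spectral disjointness.

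Earlier results on this problem impose Diophantine conditions on the base. Kułaga [Ku] constructed smooth flows without self-similarities in every genus at least two. Kanigowski, Lemańczyk and Ulcigrai [KLU] obtained disjointness of rescalings for typical Arnol'd flows on the torus. Berk and Kanigowski [BK] proved spectral disjointness of rational rescalings for a symmetric logarithm over almost every rotation. The closest result is that of Berk and Ulcigrai [BU], who proved disjointness of *rational* rescalings for *almost every minimal* flow with simple saddles in genus at least two. They list the mixing components in higher genus as an open problem. Theorem 1.1 covers these components, all real ratios and all exceptional parameters.

The main tool is a criterion for disjointness (Theorem 3.2), which says that a non-trivial joining must match the passages of the two flows near their singularities at almost every scale. We do not select good times by a Diophantine condition. We choose the scale at random, and prove that at a random scale the shear between nearby orbits is linear in time up to a bounded error, for every IET (Lemma 4.1). Ratner's shearing argument [Ra] then confines the joining locally to a curve, and an entropy count shows that it is spread along this curve. Differentiating along the curve gives two invariants which carry the unit of time.

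The use of random scales and of entropy averages is borrowed from fractal geometry [Fu, HS]. The counting of special words is classical, see [Bo].

**Outline of the paper.** Section 2 contains definitions and elementary facts on IETs. In Section 3 we state the criterion and deduce the results above from it. In Section 4 we estimate Birkhoff sums of the derivatives of the roof function. The criterion is proved in Section 5.

## 2. Basic definitions

### 2.1. Joinings and special flows

A *joining* of ergodic flows $(X,\mu,\varphi_t)$ and $(Y,\nu,\psi_t)$ is a $\{\varphi_t\times\psi_t\}$-invariant measure with marginals $\mu$ and $\nu$. The flows are *disjoint* if $\mu\otimes\nu$ is the only joining. It suffices to check this for ergodic joinings.

Put $S_nf=\sum_{i<n}f\circ T^i$. The special flow acts on $X=\{(u,r):0\le r<f(u)\}$. For $x=(u,r)$ and $\tau\ge0$ it is given by
$$\varphi_\tau x=(T^nu,\ r+\tau-S_nf(u)),$$
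where $n=n(x,\tau)$ is defined by $S_nf(u)\le r+\tau<S_{n+1}f(u)$.

The letter $C$ denotes constants which depend only on the flows. The density of $\mu$ is invariant, so it takes only one non-zero value. Since $f\in L^2$, for $E\subset[0,1)$ we have
$$\mu\{(u,r):u\in E\}\le C\operatorname{Leb}(E)^{1/2}.\tag{2.1}$$

### 2.2. Interval exchange transformations

The *$n$-word* of $u$ lists the exchanged intervals visited by $u,\dots,T^{n-1}u$. The points with the same $n$-word as $u$ form the *$n$-interval* $I_n(u)$. The distance from $u$ to its boundary is $\min_{i<n}\|T^iu\|$. Let $q_n(u)\le n$ be the least period of the $n$-word; it is non-decreasing in $n$. Put
$$D_n(u)=\sum_{i<n}\|T^iu\|^{-2}.$$

**Lemma 2.1.** *We have $\inf_uq_n(u)\to\infty$. Moreover, for every $n$, writing $q=q_n(u)$:*

*(a) If $q\le n/10$, then $T^q$ translates $I_q(u)$ by some $\alpha\ne0$, the intervals $T^iI_{2q}(u)$, $0\le i<q$, are disjoint, and $|I_q(u)|\le2/q$. For given $n$ there are at most $d$ such pairs $(q,\alpha)$.*

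*(b) $|I_n(u)|\le10/q$ and $D_n(u)\ge nq/C$. The sum of $1/q_n$ over all $n$-intervals is at most $11d$.*

*(c) $\operatorname{Leb}\{D_n>Rnq_n\}\le CR^{-1/2}$ for all $R\ge1$.*

*(d) For $1\le m\le n$ there are at most $2dn/m$ $n$-intervals whose union meets every orbit segment of length $m$.*

*Proof.* There are at most $dn$ words of length $n$. Call a word *special* if it has more than one continuation to the right. The images under $T^n$ of the $n$-intervals are disjoint, so at most $d-1$ words of each length are special.

(a) The number $\alpha$ depends only on the period word up to cyclic permutation. It is non-zero because $T$ has no periodic points. As long as the itinerary of $u$ stays periodic, the points $u+l\alpha$ lie in $I_q(u)$. So the periodic run ends, after a time bounded in terms of the period word. This gives $\inf q_n\to\infty$.

The last $\lfloor n/2\rfloor$ letters of the run form a special word. By the Fine–Wilf theorem this word determines the period word up to cyclic permutation. Hence fewer than $d$ cyclic words occur. The cyclic permutations of the period word are distinct, which gives the disjointness. Finally, $|I_{2q}(u)|=|I_q(u)|-|\alpha|\ge\frac89|I_q(u)|$.

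(b) If $q>n/10$, the intervals $T^iI_n(u)$, $0\le i\le n/10$, are disjoint. So $|I_n(u)|\le10/n$ and $D_n(u)\ge n^2/100$. If $q\le n/10$, use (a) and note that each full period contributes at least $q^2/4$ to $D_n(u)$. Words of the first kind contribute at most $10d$ to the sum, and each cyclic word from (a) contributes at most $1$.

(c) Discard the points with $\min_{i<n}\|T^iu\|<1/(n\sqrt R)$ and apply Markov's inequality. This gives $\operatorname{Leb}\{D_n>Rn^2\}\le CR^{-1/2}$, which settles the case $q>n/10$. Otherwise put $l=\lfloor n/q\rfloor$. Since $D_q$ is convex on $I_q(u)$,
$$D_n(u)\le l\big(D_q(u)+D_q(T^{(l-1)q}u)\big)+D_q(T^{lq}u).$$
Apply the previous bound to each of the at most $d$ values of $q$.

(d) A non-special word determines the next word along the orbit. Starting from any word, we reach a special one after finitely many steps, since no itinerary is eventually periodic. Take the special words, together with the words for which this number of steps lies in the least frequent residue class modulo $m$. ∎

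By (b), $D_n/n\to\infty$ uniformly. Also $\sum_{i<n}\|T^iu\|^{-4}\ge D_n^2/n$. So (1.1) gives, for all large $n$ and all $u$,
$$C^{-1}\sum_{i<n}\|T^iu\|^{-p}\le S_nf^{(p)}(u)\le C\sum_{i<n}\|T^iu\|^{-p}\qquad(p=2,4).\tag{2.2}$$
In particular $S_nf''\ge nq_n/C$. Summing over the $n$-intervals with the help of (b), we get for large $n$
$$\operatorname{Leb}\{|S_nf'|\le\varepsilon n\}\le C\varepsilon.\tag{2.3}$$

Weak mixing of smooth surface flows is proved in [KOZ]. We include a short proof for our class.

**Lemma 2.2.** *Every logarithmic flow is weakly mixing.*

*Proof.* An eigenvalue $\xi\neq0$ gives a function $h$ with $h\circ T=e^{i\xi f}h$ and $|h|=1_E$, where $E$ is the base of the ergodic component. Passing to powers of $h$, we may take $|\xi|$ arbitrarily large. We have
$$\operatorname{Leb}(E)=\int e^{i\xi S_nf}\,h\cdot\overline{h\circ T^n}.$$
Approximate $h$ in $L^1$ by a continuous function of modulus at most $1$. For large $n$ the last two factors are then almost constant on each $n$-interval. By van der Corput's lemma, the integral of $e^{i\xi S_nf}$ over such an interval is at most $C|\xi|^{-1/2}/q_n$ in modulus. Lemma 2.1(b) gives $\operatorname{Leb}(E)\le C|\xi|^{-1/2}$, a contradiction. ∎

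### 2.3. Random scales

To avoid a long hierarchy of small parameters we work in an ultrapower and use Loeb measures; see [Cu]. We write $\operatorname{st}$ for the standard part. The notations $a=O(b)$ and $a=o(b)$ mean that $a/b$ is finite and infinitesimal, respectively. We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$, and $a\sim b$ if $a/b=1+o(1)$. These relations are pointwise, so a finite bound may depend on the point.

Fix an infinite integer $N$. A *scale* is an integer $k$, uniformly distributed in $\{1,\dots,N\}$ and independent of the point. We put
$$t=2^k.$$
"Almost every $(x,k)$" refers to the resulting Loeb measure. "Almost every $\tau\le t_1$" refers to the Loeb measure of the uniform distribution on $[0,t_1]$. Almost surely $k\asymp N-k\asymp N$. Shifting $k$ by a finite integer preserves the measure.

We will also use the following principle.

**(M)** *If a property holds at almost every $(x,k)$, then for almost every $(x,k)$ and for every $t_1>0$ it holds at $(\varphi_\tau x,k)$ for almost every $\tau\le t_1$.*

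Indeed, cover the exceptional set by internal sets $E_m$ of measure less than $4^{-m}$. By the maximal ergodic inequality and the Borel–Cantelli lemma, almost surely the following holds for all large standard $m$: every initial orbit segment spends at most a fraction $2^{-m}$ of its time in $E_m$.

In particular, $f(T^{n(x,\tau)}u)$ is finite for almost every $\tau\le t_1$. Therefore a set of $o(t_1)$ values of $n(x,\tau)$ corresponds to a null set of $\tau\le t_1$.

## 3. Criterion on disjointness

### 3.1. Two invariants

**Lemma 3.1.** *For almost every $(x,k)$, with $x=(u,r)$ and $q=q_t(u)$, the following hold.*

*(a) $S_nf(u)\asymp n$ for all $n\ge1$.*

*(b) If $n\asymp t$, then $q_n(u)\asymp q$ and $D_n(u)\asymp tq$. If $n=o(t)$, then $D_n(u)=o(t^2)$.*

*(c) Suppose that $q=o(t)$. Then $q_n(u)=q$ for $n\asymp t$, the translation $\alpha$ is $o(1/t)$, and $\min_{i<q}\|T^iu\|\asymp1/q$. Put $\Xi=S_qf$. At all points within distance $o(1/q)$ of $u$,*
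$$\Xi\asymp q,\qquad\Xi''\asymp q^2,\qquad\Xi^{(4)}\asymp q^4,$$
$$S_q|f'|=O(q\log q),\qquad S_q|f^{(p)}|=O(q^p)\quad(2\le p\le5).$$

*Proof.* Part (a) follows from the maximal ergodic inequality.

The numbers $\log_2(q_{2^{k+1}}/q_{2^k})$, $k\le N$, are non-negative with sum at most $N+1$. So they are almost surely finite, and $q_n\asymp q$ for $n\asymp t$. Lemma 2.1(b) and (c) give $D_n\asymp tq$. By Lemma 2.1(c) and Borel–Cantelli, $D_{2^{-m}t}\le2^{-m}t^2$ for all large standard $m$. This proves (b).

In (c), the Fine–Wilf theorem gives $q_n=q$. Hence $|\alpha|(n/q-2)\le2/q$ for all $n\asymp t$, so $\alpha=o(1/t)$. For given $k$ there are at most $d$ values of $q$, so Lemma 2.1(c) gives $D_q(u)=O(q^2)$ almost surely. By Lemma 2.1(a), $u$ is then at distance $\asymp1/q$ from the ends of $I_q(u)$ and of $I_{2q}(u)$. Consequently the points $T^iu$, $i<q$, are $c/q$-separated for some standard $c>0$. The estimates follow from (1.1) and (2.2). ∎

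We say that $x$ is *balanced* at scale $k$ if $q\asymp t$, and *cylindrical* if $q=o(t)$. Almost surely this does not change under finite shifts of $k$. Note that $q$ is always infinite.

With $n=n(x,\tau)$, define the *weight*
$$W(x,\tau)=\frac{(S_nf''(u))^2}{S_nf^{(4)}(u)}.$$
Let $\tau\asymp t$. In the balanced case $\min_{i<n}\|T^iu\|\asymp1/t$, so $S_nf''\asymp t^2$, $S_nf^{(4)}\asymp t^4$ and $W\asymp1$. In the cylindrical case $W\asymp t/q$ is infinite. In that case define the *crossing time*
$$\Theta(x,k)=\frac{\Xi(u)}{|\alpha|}\left(\frac{\Xi''(u)}{\Xi^{(4)}(u)}\right)^{1/2}.$$
We have $\Theta\asymp1/|\alpha|$, and so $t=o(\Theta)$.

**Theorem 3.2.** *Let $\rho$ be an ergodic joining of two logarithmic flows which is not the product measure. Then for almost every $(x,y,k)$, where $(x,y)$ has law $\rho$, one of the following holds:*

*(i) $x$ and $y$ are both balanced at scale $k$, and $W(x,\tau)\sim W(y,\tau)$ for almost every $\tau\in[t,2t]$;*

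*(ii) $x$ and $y$ are both cylindrical at scale $k$, and $\Theta(x,k)\sim\Theta(y,k)$.*

The proof is given in Section 5. We first derive the main results from it.

### 3.2. Disjointness of rescalings

*Proof of Theorem 1.2.* The flow $\psi_t=\varphi_{st}$ is again logarithmic. For $s>0$ it is built over $T$ under $f/s$. For $s<0$ it is built over $T^{-1}$ under $f\circ T^{-1}/|s|$. Denote its invariants by $W^\psi$ and $\Theta^\psi$. Almost surely
$$W^\psi(y,\tau)\sim|s|^{-1}W(y^*,|s|\tau),\qquad\Theta^\psi(y,k)\sim|s|^{-1}\Theta(y^{**},k),\tag{3.1}$$
the second relation in the cylindrical case, for points $y^*,y^{**}$ of law $\mu$ which we now specify.

For $s>0$, (3.1) holds by definition with $y^*=y^{**}=y$. For $s<0$ take $y^*=\varphi_{s\tau}y$. The sums on the two sides then run over the same orbit segment, up to its finite end terms. Take $y^{**}=\varphi_{-Lt}y$, with a standard $L$ so large that the orbit from $y^{**}$ to $y$ almost surely crosses the base more than $t$ times. By Lemma 3.1(c) this whole segment is periodic, with the same $q$ and $|\alpha|$. The points of any two periods in it differ by $o(1/q)$, which gives the second relation.

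Suppose that $\varphi$ and $\psi$ have a non-product ergodic joining. Let $\log_2\tau$ be uniform in $[k,k+1]$. Multiplication of $\tau$ by $|s|$ preserves its Loeb distribution. By Theorem 3.2 and (3.1), the law of $\operatorname{st}W(x,\tau)\in(0,\infty]$ is invariant under multiplication by $|s|\ne1$. So it is concentrated at $\infty$, and alternative (ii) holds almost surely. Thus
$$\log\Theta(y^{**},k)=\log\Theta(x,k)+\log|s|+o(1).$$

Put $\chi_k(\ell)=\sum_\alpha\arctan(\ell+\log|\alpha|)$, where $\alpha$ runs over the at most $d$ translations given by Lemma 2.1(a) for $n=t$. These functions are increasing and uniformly bounded. Almost surely $\log\Theta(x,k)+\log|\alpha|$ is finite for one of these $\alpha$. Therefore
$$\chi_k(\log\Theta(y^{**},k))-\chi_k(\log\Theta(x,k))$$
is almost surely non-infinitesimal and has the sign of $\log|s|$. But its expectation is zero, since $(x,k)$ and $(y^{**},k)$ have the same law. This is a contradiction. ∎

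*Proof of Theorem 1.1.* The surface decomposes into finitely many periodic and minimal components, see [Ul], and $\mu$ is carried by a minimal one. Choose a closed transversal inside it, parametrized by flux. The first return map $T$ has no periodic points. It is a rotation on each arc of the complement of a finite set $\Sigma$, which consists of the points that fall into a saddle before returning. The set $\Sigma$ is non-empty, since otherwise the component would be a torus without fixed points.

By the isochore Morse lemma [CV], on each side of each $\beta\in\Sigma$ the return time has the form
$$f(u)=-c(u)\log|u-\beta|+c_1(u),$$
where $c,c_1$ are smooth up to $\beta$ and $c(\beta)>0$. Replace $f$ by the cohomologous function $\frac12(f+f\circ T)$. It has singularities of this form on both sides of every point of $\Sigma\cup T^{-1}\Sigma$. Cut the circle at a point of $\Sigma$. We obtain an IET with endpoints $\Sigma\cup T^{-1}\Sigma$ and a roof satisfying (1.1). Apply Theorem 1.2 with $s=L/K$. ∎

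The same averaging shows that Theorem 1.2 applies over *every* irrational rotation to the roofs $-C_1\log u-C_2\log(1-u)+g(u)$, with $C_1,C_2>0$ and $0<g\in C^5$.

*Proof of Corollary 1.3.* Let $\eta$ be a joining of $\varphi_K$ and $\varphi_L$. Then $\int_0^1(\varphi_{Kt}\times\varphi_{Lt})_*\eta\,dt$ is a joining of the flows, so it equals $\mu\otimes\mu$. This measure is ergodic for $\varphi_K\times\varphi_L$ by Lemma 2.2, and hence $\eta=\mu\otimes\mu$.

A generic point for $\varphi_1$ is generic for each $\varphi_p$, $p\in\mathbb N$, because $\varphi_p$ is ergodic. So $(x,x)$ is generic for $\mu\otimes\mu$ under $\varphi_p\times\varphi_{p'}$ for distinct primes $p,p'$. The criterion of [BSZ] finishes the proof. ∎

## 4. Estimates on Birkhoff sums of derivatives

### 4.1. Linearity of the shear

Put $\sigma(x,\tau)=S_{n(x,\tau)}f'(u)$. The quotient $\sigma(x,\tau)/\tau$ may be infinite, as it is for typical asymmetric singularities. The next lemma says that at a random scale it varies only by a finite amount.

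**Lemma 4.1.** *There is an internal family of functions $A_0,\dots,A_N$ on $X$ such that for almost every $(x,k)$:*

*(a) $A_k(x)=O(N)$, and for some finite $K$ we have $|A_l(x)-A_k(x)|\le K2^{|l-k|/10}$ for all $l\le N$;*

*(b) for every infinite $t_1=O(t)$ and almost every $\tau\le t_1$,*
$$\sigma(x,\tau)=A_k(x)\tau+O(\sqrt{t_1t});$$

*(c) $|\sigma(x,\tau)|\asymp(1+|A_k(x)|)\,t$ for almost every $\tau\le t$.*

We prove the lemma in Subsection 4.3, after drawing its consequences. We call $(x,k)$ *typical* if the conclusions of Lemmas 3.1 and 4.1 and of Subsection 2.3 hold at it.

### 4.2. The delay between nearby orbits

Fix a typical $(x,k)$ and write $A=A_k(x)$. For a displacement $\delta$ define the *delay*
$$a(\tau)=S_nf(u+\delta)-S_nf(u),\qquad n=n(x,\tau).$$
We say that $\delta$ is *admissible up to time $t_1$* if $|\delta|\le\frac12\|T^iu\|$ for $0\le i\le n(x,t_1)$. In that case, for $\tau\le t_1$,
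$$|a(\tau)-\delta\sigma(x,\tau)|\le C\delta^2D_n(u).\tag{4.1}$$

**Short times.** Let $\delta=O(1/t)$, and let $t_1=o(t)$ be infinite. By Lemmas 3.1(b) and 4.1(b), $\delta$ is admissible up to time $t_1$, and
$$a(\tau)=A\delta\tau+o(1)\quad\text{for almost every }\tau\le t_1.\tag{4.2}$$

**Times of order $t$.** Let $L$ be standard. For almost every $\tau\le Lt$ define
$$F_\tau(w)=\operatorname{st}\big(S_nf(u+w/t)-S_nf(u)-A\tau w/t\big),\qquad n=n(x,\tau).$$
We have $\sum_{i\le n}\|T^iu\|^{-p}=O(t^p)$ for $2\le p\le 5$. So $F_\tau$ is a real $C^4$ function on a neighbourhood of $0$, which depends on $(x,k)$ and $L$ but not on $\tau$. It satisfies $F_\tau(0)=0$ and
$$F_\tau'(0)=\operatorname{st}\frac{\sigma(x,\tau)-A\tau}{t},\qquad F_\tau^{(p)}(0)=\operatorname{st}\frac{S_nf^{(p)}(u)}{t^p}\quad(p=2,3,4).\tag{4.3}$$
If $w=\operatorname{st}(t\delta)$ lies in this neighbourhood, then $\delta$ is admissible up to time $Lt$, and
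$$a(\tau)=A\delta\tau+F_\tau(w)+o(1).\tag{4.4}$$

**Long times in a cylinder.** In the cylindrical case we can follow the delay for much longer.

**Lemma 4.2.** *Let $x$ be cylindrical at scale $k$, and let $\delta\asymp1/t$. There is an internal $C^4$ function $\tilde a$ with $\tilde a(0)=0$, whose first four derivatives at $0$ are infinitesimal, such that for every infinite $t_1=o(\Theta(x,k))$:*

*(a) $\tilde a^{(p)}(\tau)\sim\delta\,\alpha^{p-1}\,\Xi^{(p)}(u)/\Xi(u)^p$ for $p=2,4$ and all $\tau\le t_1$;*

*(b) $\delta$ is admissible up to time $t_1$, and $a(\tau)=\tilde a(\tau)+o(1)$ for almost every $\tau\le t_1$.*

*Proof.* Define
$$\Psi(v)=\frac{\Xi(v+\delta)-\Xi(v)}{\Xi(v)},\qquad\gamma'=\frac{\alpha}{\Xi(\gamma)},\quad\gamma(0)=u,\qquad\tilde a(\tau)=\int_0^\tau\Psi\circ\gamma.$$
Up to time $t_1$ the path $\gamma$ stays within distance $o(1/q)$ of $u$, so Lemma 3.1(c) applies along it.

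(a) In the variables $\xi=q(v-u)$ and $\vartheta=\alpha\tau$, the path satisfies $d\xi/d\vartheta=q/\Xi$. We have
$$\frac\Psi\delta=\frac q\Xi\,P,\qquad P=\frac{\Xi(v+\delta)-\Xi(v)}{q\delta}=O(\log q).$$
The first three $\xi$-derivatives of $q/\Xi$ are $O(q^{-1}\log q)$. Also $\partial_\xi^{p-1}P=\Xi^{(p)}(u)/q^p+o(1)$ for $p=2,3,4$. So all terms containing a derivative of $q/\Xi$ are infinitesimal, and
$$\tilde a^{(p)}=\delta\alpha^{p-1}\big(\Xi^{(p)}(u)/\Xi(u)^p+o(1)\big)\qquad(p=2,3,4).$$
The quotient in brackets is $\asymp1$ for $p=2,4$. This proves (a). Together with $\tilde a'=O(\delta\log q)$, it also proves the claim about the derivatives at $0$.

(b) The orbit of $x$ consists of successive turns. The $l$-th turn starts above $u_l=u+l\alpha$, lasts $\Xi(u_l)$, and adds $\Psi(u_l)\Xi(u_l)$ to the delay. Admissibility holds because $u_l-u$ and $\delta$ are $o(1/q)$.

Put $\gamma_0=u_l$ during the $l$-th turn. The path $\gamma$ reaches $u_l$ at time $\alpha^{-1}\int_u^{u_l}\Xi$. Comparison with a Riemann sum shows that this differs from the start of the $l$-th turn by $O(\log q)$. Hence $\gamma-\gamma_0=O(\alpha)$. Since $\Psi'=O(\delta q)$, we get $\tilde a(\tau)=\int_0^\tau\Psi\circ\gamma_0+o(1)$.

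So only the last incomplete turn contributes to $a-\tilde a$. Put $A'=\Xi'(u)/\Xi(u)$, so that $\Psi=\delta(A'+o(1))$. If $n(x,\tau)=lq+i$ with $0\le i<q$, then Lemma 3.1(c) gives
$$a(\tau)-\tilde a(\tau)=e(i)+o(1),\qquad e(i)=\delta\big(S_if'(u)-A'S_if(u)\big).$$
For $\tau=O(q)$ we have $\tilde a(\tau)=A'\delta\tau+o(1)$. By (4.2), it follows that $e(i)=(A-A')\delta\tau+o(1)$ for almost every $\tau$ in the first two turns. For almost every $i$ this holds at two times which are one turn apart. Hence $(A-A')\delta q=o(1)$, and $e(i)=o(1)$ for almost every $i<q$. The first of these facts, with (4.2), proves (b) for $t_1\le q$. The second proves it for $t_1\ge q$. ∎

### 4.3. Proof of Lemma 4.1

Let $\hat f$ be $f'$ truncated at $\pm4^N$. Define
$$A_0(u,r)=\frac{\hat f(u)}{f(u)},\qquad A_{j+1}(x)=2^{-j}\int_0^{2^j}A_j(\varphi_\theta x)\,d\theta.$$
Then $\|A_j\|_{L^1(\mu)}\le CN$. Let $\omega_j(x)$ be the oscillation of $\theta\mapsto A_j(\varphi_\theta x)$ on $[0,2^j]$. The key estimate below is a standard statement, uniform in $N$.

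**Lemma 4.3.** *For all $N\ge1$ and $R\ge1$,*
$$\sum_{j=0}^N\mu\{\omega_j>R\}\le CNR^{-1/6}.$$

*Proof.* In this proof $t=2^j$. Put
$$V_j(x)=t^{-2}\iint_{[t/4,\,3t/4]^2}|A_j(\varphi_\theta x)-A_j(\varphi_{\bar\theta}x)|\,d\theta\,d\bar\theta.$$
Cover $[0,3t]$ by eleven intervals of length $t/2$, consecutive ones overlapping by a half. This gives $\omega_{j+1}\le C\sum_{i=-1}^9V_j\circ\varphi_{it/4}$. So it suffices to bound the tails of $\omega_0$ and of the $V_j$. We may assume that $R$ is large.

We have $V_j\le C\max_{i\le Ct}\|T^iu\|^{-1}$, and similarly for $\omega_0$. By (2.1), $\mu\{V_j>R\}\le C(t/R)^{1/2}$. This is sufficient when $t^2\le R$. Assume from now on that $t^2>R$. Put $\varepsilon=R^{-1/3}$ and $m=\lceil\varepsilon t\rceil\le2\varepsilon t$.

**Claim.** *Outside a set of measure $C\varepsilon^{1/2}$, the space $X$ splits into at most $C/\varepsilon$ classes with the following property. For $x,\bar x$ in one class there is $b$, $|b|\le t/4$, such that*
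$$|A_j(\varphi_\theta x)-A_j(\varphi_{\theta+b}\bar x)|\le C\varepsilon^{-2}\quad\text{for all }\theta\in[t/4,3t/4].$$

Choose an integer $n$ with $m\le n\le Ct$ and $n\inf f\ge2t$. Keep only the points $x=(u,r)$ with
$$S_{2m}f(u)\le t/4,\qquad|I_{2n}(T^mu)|\,D_{2n}(T^mu)\le20\varepsilon^{-2}n.$$
By Markov's inequality, Lemma 2.1 and (2.1), this discards measure at most $C\varepsilon^{1/2}$.

Lemma 2.1(d) provides at most $C/\varepsilon$ $3n$-intervals whose union meets every orbit segment of length $m$. Let $T^iu$, $0\le i<m$, be the first visit to one of them, say $J$. We classify the points $x$ according to $J$. Put $v=T^{m+i}u$. Then $x$ reaches $(v,0)$ within time $t/4$. Moreover $T^{m-i}J\subset I_{2n}(T^mu)$ and $D_n(v)\le D_{2n}(T^mu)$, so $|J|D_n(v)\le20\varepsilon^{-2}n$.

Let $v,\bar v$ come from two points of one class, and put $D=D_n(v)+D_n(\bar v)$. They lie in one $n$-interval, and $|v-\bar v|\le|J|$. By (1.1) and the Cauchy–Schwarz inequality,
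$$\sum_{i<n}|\hat f(T^iv)-\hat f(T^i\bar v)|\le C|J|D,\qquad\sum_{i<n}|\hat f(T^iv)|\le C\sqrt{nD},$$
$$\max_{i\le n}|S_if(v)-S_if(\bar v)|\le C|J|\sqrt{nD}.$$
The function $A_j$ is obtained by averaging $A_0$ along the flow against a kernel $\mathcal H$ supported in $[0,t]$, with $\mathcal H\le2/t$ and Lipschitz constant at most $8/t^2$. For $0\le\theta\le t$,
$$A_j(\varphi_\theta(v,0))=\sum_{i<n}\hat f(T^iv)\int_0^1\mathcal H\big(S_if(v)+\lambda f(T^iv)-\theta\big)\,d\lambda.$$
Replacing $v$ by $\bar v$ changes this by at most $C|J|D/t+C|J|nD/t^2\le C\varepsilon^{-2}$. This proves the Claim, with $b$ the difference of the arrival times at $(\bar v,0)$ and $(v,0)$.

Now consider the mean differences
$$\Gamma_j=\iint|A_j(x)-A_j(\bar x)|\,d\mu(x)\,d\mu(\bar x)\le CN.$$
Let $Z=A_j(\varphi_\theta x)-A_j(\varphi_{\bar\theta}\bar x)$, with $\theta,\bar\theta$ independent and uniform in $[0,t]$. By invariance of $\mu$,
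$$\Gamma_j-\Gamma_{j+1}=\iint\big(\mathbb E|Z|-|\mathbb EZ|\big)\,d\mu\,d\mu=2\iint\min(\mathbb EZ_+,\mathbb EZ_-)\,d\mu\,d\mu.$$
In particular $\Gamma_j$ is non-increasing in $j$.

Suppose that $x,\bar x$ lie in one class and $V_j(x)>R$. Restrict $\theta$ and $\bar\theta-b$ to $[t/4,3t/4]$. The Claim gives
$$\mathbb EZ_\pm\ge V_j(x)/2-C\varepsilon^{-2}\ge R/4.$$
Let $p_j$ be the measure of the set of kept points with $V_j>R$. By the Cauchy–Schwarz inequality over the classes, $\Gamma_j-\Gamma_{j+1}\ge R\varepsilon p_j^2/C$. Hence $\sum_jp_j^2\le CNR^{-2/3}$, and so $\sum_jp_j\le CNR^{-1/3}$. The discarded sets contribute at most $CNR^{-1/6}$. ∎

*Proof of Lemma 4.1.* Sum the bound of Lemma 4.3 over the values of $j-k$. The probability that $\omega_j(x)>K2^{|j-k|/10}$ for some $j\le N$ is then at most $CK^{-1/6}$. So almost surely
$$\omega_j(x)\le K2^{|j-k|/10}\quad\text{for some finite }K\text{ and all }j\le N.\tag{4.5}$$
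Since $|A_{j+1}-A_j|\le\omega_j$, this gives the second part of (a). The first part is Markov's inequality.

For (b), choose $l$ with $t_1\le2^l<2t_1$, and let $\tau\le t_1$. The integrals of $A_{j+1}$ and of $A_j$ along the orbit from $x$ to $\varphi_\tau x$ differ by at most
$$2^j\big(|A_j(\varphi_\tau x)-A_j(x)|+\omega_j(x)+\omega_j(\varphi_\tau x)\big).$$
For $j<l$, the first term in brackets is at most $\sum_{i=j}^l(\omega_i(x)+\omega_i(\varphi_\tau x))$. Summing over $j<l$, we get
$$\Big|\int_0^\tau A_0(\varphi_\theta x)\,d\theta-\tau A_l(x)\Big|\le C\sum_{j\le l}2^j\big(\omega_j(x)+\omega_j(\varphi_\tau x)\big).$$
By (M), (4.5) also holds at $\varphi_\tau x$ for almost every $\tau\le t_1$. So the right-hand side is $O(2^l2^{|k-l|/10})=O(\sqrt{t_1t})$. By (a), so is $\tau(A_l-A_k)$.

Almost surely the truncation does not affect the orbit up to time $2^N$. By (M) again, the integral therefore equals $\sigma(x,\tau)+O(1)$ for almost every $\tau\le t_1$. This proves (b).

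By (2.3) and Fubini's theorem, $\sigma(x,\tau)/t$ is non-infinitesimal for almost every $\tau\le t$. Together with (b), this gives (c). ∎

## 5. Proof of the criterion

Let $\rho$ be a non-product ergodic joining of logarithmic flows $(X,\mu,\varphi_t)$ and $(Y,\nu,\psi_t)$. We write $z=(x,y)$, $x=(u,r)$, $y=(v,r')$, and $z_\tau=(\varphi_\tau x,\psi_\tau y)$. The objects $A_k,a,\tilde a,F_\tau$ for the second flow are denoted by $B_k,b,\tilde b,G_\tau$.

### 5.1. Finite relative delays vanish

For $c\ne0$ the map $\psi_c$ is ergodic, by Lemma 2.2. Hence $\mathrm{id}\times\psi_c$ does not preserve $\rho$, since otherwise $\rho$ would be the product measure. This map commutes with the flow and is continuous $\rho$-almost everywhere. So it never takes a $\rho$-generic point to a $\rho$-generic point.

Choose increasing compact sets $\mathcal K_m$ with $\rho(\mathcal K_m)\to1$. We take them to consist of generic points whose two coordinates lie strictly between floor and roof and have orbits that avoid the singularities. By the maximal inequality and Egorov's theorem, there are sets $\mathcal G$ of measure arbitrarily close to $1$, each contained in some $\mathcal K_{m_0}$, such that
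$$\sup_{z\in\mathcal G}\ \sup_{t_1>0}\ \frac1{t_1}\operatorname{Leb}\{\tau\le t_1:z_\tau\notin\mathcal K_m\}\to0\quad\text{as }m\to\infty.\tag{5.1}$$
Fix such a $\mathcal G$. It suffices to prove Theorem 3.2 for $z\in{}^*\mathcal G$.

Let $z,\bar z\in{}^*\mathcal G$ be such that $\delta=\bar u-u$ and $\delta'=\bar v-v$ are infinitesimal. Let $a$ and $b$ be the corresponding delays.

**Lemma 5.1.** *If $\delta,\delta'$ are admissible up to an infinite time $t_1$, then for almost every $\tau\le t_1$ the number $a(\tau)-b(\tau)$ is either infinitesimal or infinite.*

*Proof.* The generic points $\operatorname{st}z$ and $\operatorname{st}\bar z$ have the same base coordinates. By the remark above, $r-\bar r=r'-\bar r'+o(1)$.

For almost every $\tau\le t_1$, the point $z_\tau$ lies in ${}^*\mathcal K_m$ for some standard $m$. For such $\tau$ put $\bar\tau=\tau+a(\tau)+r-\bar r$. Then $\varphi_{\bar\tau}\bar x$ lies above $T^{n(x,\tau)}\bar u$, at the same height as $\varphi_\tau x$. So the map $\tau\mapsto\bar\tau$ is an injective piecewise translation. Admissibility gives $\bar\tau=O(t_1)$. By (5.1), for almost every $\tau$ the point $\bar z_{\bar\tau}$ also lies in ${}^*\mathcal K_{m'}$ for some standard $m'$.

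Similarly, the orbit of $\bar y$ is infinitesimally close to $\psi_\tau y$ at time $\tau+b(\tau)+r'-\bar r'$. If $a(\tau)-b(\tau)$ is finite, with standard part $c$, it follows that $\operatorname{st}\bar z_{\bar\tau}=(\mathrm{id}\times\psi_c)(\operatorname{st}z_\tau)$. Both points are generic, so $c=0$. ∎

Let $P\ne0$ be a polynomial of degree at most $4$ with infinitesimal coefficients and $P(0)=0$. Its *exit time* is the least $t_1>0$ with $|P(t_1)|=1$. The exit time is infinite, and $P^{(p)}(0)\,t_1^p=O(1)$ for all $p$. The standard part of $\theta\mapsto P(\theta t_1)$ is a non-zero polynomial. So Lemma 5.1 has the following consequence.

**Corollary 5.2.** *Let $t_1$ be the exit time of $P$, and let $\delta,\delta'$ be admissible up to time $t_1$. Then the relation $a-b=P+o(1)$ cannot hold almost everywhere on $[0,t_1]$.*

### 5.2. The joining is spread along a curve

Let $z\in{}^*\mathcal G$, with $(x,k)$ and $(y,k)$ typical. Write $A=A_k(x)$ and $B=B_k(y)$. A *neighbour* of $z$ is a point $\bar z\in{}^*\mathcal G$ with $\delta,\delta'=O(1/t)$. Its *position* is
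$$w=(w_1,w_2)=\operatorname{st}(t\delta,t\delta')\in\mathbb R^2.$$
Let $\mathcal Z$ be the set of positions of all neighbours.

For every neighbour the number $\lambda=(A\delta-B\delta')t$ is finite. Otherwise the polynomial $(A\delta-B\delta')\tau$, whose coefficient is $O(N/t)=o(1)$, would have exit time $o(t)$. Then (4.2) would contradict Corollary 5.2.

Now let $L$ be standard and let $w$ be small enough. By (4.4), $a-b$ is finite almost everywhere on $[0,Lt]$. By Lemma 5.1 it is infinitesimal. With $\theta=\operatorname{st}(\tau/t)$, this reads
$$\theta\operatorname{st}\lambda+F_\tau(w_1)-G_\tau(w_2)=0\quad\text{for almost every }\tau\le Lt.\tag{5.2}$$

**Lemma 5.3.** *Near $0$, the set $\mathcal Z$ is contained in a $C^4$ curve. For almost every $(z,k)$, the point $0$ is not isolated in $\mathcal Z$.*

*Proof.* If $|A|+|B|$ is infinite, then the finiteness of $\lambda$ shows that $\mathcal Z$ lies in a line. Otherwise $\operatorname{st}\lambda=(\operatorname{st}A)w_1-(\operatorname{st}B)w_2$. Choose countably many neighbours whose positions are dense in $\mathcal Z$ near $0$. Choose $\tau\le t$ for which Lemma 4.1(c) holds in both flows and (5.2) holds for all these neighbours. The left-hand side of (5.2) is a $C^4$ function of $w$. Its partial derivatives at $0$ are $\operatorname{st}(\sigma(x,\tau)/t)$ and $-\operatorname{st}(\sigma(y,\tau)/t)$, and they are non-zero. This proves the first statement.

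Let $\mathcal Q_k$ be the partition of $\mathcal G$ according to the dyadic square of side $2^{-k}$ containing $(u,v)$. Under $\rho(\cdot\,|\,\mathcal G)$ the variable $u$ has bounded density, so the entropy in bits satisfies $H(\mathcal Q_k)\ge k-O(1)$. Hence, for standard $\ell$,
$$\frac1N\sum_{k=1}^NH(\mathcal Q_{k+\ell}\,|\,\mathcal Q_k)\ge\ell-o(1).$$
Let $M_\ell(z,k)\le4^\ell$ be the number of non-empty atoms of $\mathcal Q_{k+\ell}$ inside $\mathcal Q_k(z)$. Finite shifts of $k$ preserve the measure, so for every standard $m$ the Loeb expectation satisfies
$$\mathbb E\log_2M_\ell(z,k+m)\ge\ell.$$
By the first statement, almost surely $M_\ell(z,k+m)\le C_02^\ell$ for all large $m$, with an absolute constant $C_0$. If $0$ is isolated in $\mathcal Z$, then $M_\ell(z,k+m)\le4$ for all large $m$. Let $\pi$ be the probability of this event. Letting $m\to\infty$, we get
$$\ell\le(1-\pi)(\ell+\log_2C_0)+2\pi.$$
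Since $\ell$ is arbitrary, $\pi=0$. ∎

Fix a sequence of neighbours whose positions are non-zero and tend to $0$. The displacements $\delta$ and $\delta'$ might have different orders of magnitude, so we attach a separate scale to each. By symmetry assume that $|A|\le|B|$, and put
$$j=k+\Big\lfloor\log_2\frac{1+|B|}{1+|A|}\Big\rfloor,\qquad t_x=2^k,\qquad t_y=2^j.$$

**Lemma 5.4.** *Almost surely $(y,j)$ is typical. Along the sequence, $\operatorname{st}(t_x\delta)$ and $\operatorname{st}(t_y\delta')$ are eventually non-zero and tend to $0$, and their ratio has a finite non-zero limit.*

*Proof.* We have $j=k+O(\log N)$, so almost surely $j\le N$. Fix a standard $K$, and restrict to the internal set on which the inequality in Lemma 4.1(a) holds with this $K$ for both flows. There
$$\big|\log_2(1+|A_l|)-\log_2(1+|A_k|)\big|\le|l-k|/10+\log_2(1+K),$$
and the same holds for $B$. So for fixed $z$ the map $k\mapsto j$ has multiplicity bounded in terms of $K$. Null sets of pairs $(y,j)$ therefore pull back to null sets. This proves the first claim.

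Choose $\tau\le t$ for which Lemma 4.1(c) holds in both flows and (5.2) holds along the tail of the sequence. Put $p_x=\sigma(x,\tau)/t$ and $p_y=\sigma(y,\tau)/t$. By (4.1),
$$|p_xt\delta-p_yt\delta'|\le K'|w|^2,$$
where $K'$ is finite and does not depend on the neighbour. The numbers $1/p_x$ and $p_x/p_y$ are finite. Dividing by $p_y$, we see that $|w|/|w_1|$ is eventually bounded. Dividing by $p_x$, we then see that $\operatorname{st}(t\delta'p_y/p_x)/w_1\to1$. It remains to note that $t|p_y/p_x|\asymp t_y$. ∎

### 5.3. Matching the invariants

*Proof of Theorem 3.2.* For the moment the type of $x$ refers to scale $k$, and the type of $y$ to scale $j$. Step 1 uses only the conclusions of Lemma 5.4, so it also applies with $x$ and $y$ interchanged.

**Step 1. If $x$ is balanced, then $y$ is balanced and $t_y=O(t_x)$.**

Write $t=t_x$. Since $x$ is balanced, $\|T^iu\|=O(1/t)$ for some $i<t$. By Lemma 3.1(a) and (b), this passage happens at a time $\asymp t$. Fix a standard $L$ such that it happens before time $Lt/2$. By (1.1) and (4.3), the function $\tau\mapsto F_\tau''(0)$ is non-decreasing and has a positive jump at this passage.

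Suppose that the assertion fails, and take a neighbour far enough along the sequence. We define a polynomial $P$ as follows.

- If $t_y/t$ is infinite, put $P(\tau)=B_j(y)\delta'\tau$.
- Otherwise $y$ is cylindrical. Let $P$ be the Taylor polynomial of degree $2$ of $\tilde b$ at $0$.

In both cases, if $t_1=O(t)$ is infinite and $t_1^2P''=O(1)$, then $\delta'$ is admissible up to time $t_1$ and
$$b=P+o(1)\quad\text{almost everywhere on }[0,t_1].\tag{5.3}$$
In the first case this is (4.2). In the second case $P''\asymp1/(t_y\Theta(y,j))$, so $t_1=o(\Theta(y,j))$ and Lemma 4.2 applies.

Put $Q(\tau)=A\delta\tau-P(\tau)$. If $Q$ had exit time $o(t)$, then (4.2) and (5.3) would contradict Corollary 5.2. So $Q$ is finite on $[0,Lt]$, and (5.3) holds with $t_1=Lt$. By (4.4) and Lemma 5.1,
$$F_\tau(w_1)=-\operatorname{st}Q(\tau)\quad\text{for almost every }\tau\le Lt.$$
Thus, along a sequence of non-zero $w_1\to0$, the function $\tau\mapsto F_\tau(w_1)$ agrees almost everywhere with a polynomial of degree at most $2$ in $\theta$. This finite-dimensional space is closed under almost everywhere limits. It therefore contains
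$$F_\tau'(0)=\lim\frac{F_\tau(w_1)}{w_1}\qquad\text{and}\qquad F_\tau''(0)=\lim\frac{2\big(F_\tau(w_1)-w_1F_\tau'(0)\big)}{w_1^2}.$$
This contradicts the jump of $F''_\tau(0)$.

By Step 1 and its mirror image, either both points are cylindrical, or both are balanced and $j-k$ is finite.

**Step 2. Both points are cylindrical.**

Fix one neighbour far along the sequence, and write $\Theta_x=\Theta(x,k)$, $\Theta_y=\Theta(y,j)$. We claim that
$$\tilde a^{(p)}(0)\sim\tilde b^{(p)}(0)\qquad(p=2,4).\tag{5.4}$$
Suppose that this fails for some $p$. Let $P$ be the Taylor polynomial of degree $p$ of $\tilde a-\tilde b$ at $0$, and let $t_1$ be its exit time. Both sides of (5.4) are $O(P^{(p)})$, and hence $O(t_1^{-p})$. By Lemma 4.2(a),
$$t_1^p=O(t_x\Theta_x^{p-1})=o(\Theta_x^p).$$
In the same way $t_1=o(\Theta_y)$. Lemma 4.2 and Taylor's formula now give $a-b=P+o(1)$ almost everywhere on $[0,t_1]$. This contradicts Corollary 5.2 and proves (5.4).

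By Lemma 4.2(a), $\tilde a''(0)/\tilde a^{(4)}(0)\sim\Theta_x^2$ and $\tilde a''(0)\asymp1/(t_x\Theta_x)$. The same holds for $y$. So (5.4) gives first $\Theta_x\sim\Theta_y$, and then $t_x\asymp t_y$. Hence $j-k$ is finite. By Lemma 3.1(c), $y$ is cylindrical at scale $k$ and $\Theta(y,k)=\Theta_y$. This is alternative (ii).

**Step 3. Both points are balanced.**

Here $j-k$ is finite, so both points are balanced at scale $k$. By Lemmas 5.3 and 5.4, along the tail of the sequence $w_2=\Phi(w_1)$, where $\Phi$ is $C^4$ and $\kappa=\Phi'(0)\ne0$. Using (5.2) at one time with $\theta>0$, we also get $\operatorname{st}\lambda=\Lambda(w_1)$ for a $C^4$ function $\Lambda$. The functions $\Phi$ and $\Lambda$ do not depend on $\tau$.

For every standard $L$ and almost every $\tau\le Lt$, the $C^4$ function $\theta\Lambda+F_\tau-G_\tau\circ\Phi$ has zeros accumulating at $0$. By Rolle's theorem its first four derivatives vanish at $0$. Evaluating all derivatives at $0$, we obtain
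$$|F_\tau''-\kappa^2G_\tau''|\le K\big(\theta+|G_\tau'|\big),\tag{5.5}$$
$$|F_\tau^{(4)}-\kappa^4G_\tau^{(4)}|\le K\big(\theta+|G_\tau'|+|G_\tau''|+|G_\tau'''|\big),\tag{5.6}$$
where the real numbers $K$ and $\kappa$ depend only on $(z,k)$.

Take $\tau=2^{k+m+\eta}$, with $m$ standard and $\eta$ uniform in $[0,1]$. We work on the event that both points are balanced, which is invariant under finite shifts of $k$. By (4.3), the joint law of
$$\theta^{-p}F_\tau^{(p)},\quad\theta^{-p}G_\tau^{(p)}\qquad(p=2,3,4)$$
does not depend on $m$. For $p=2,4$ these variables are positive. Moreover
$$\theta^{-1}G_\tau'=\operatorname{st}\frac{\sigma(y,\tau)-B_{k+m}\tau}{\tau}+\operatorname{st}(B_{k+m}-B_k).$$
The law of the first term does not depend on $m$. The second term grows at most like $2^{m/10}$, by Lemma 4.1(a).

Divide (5.5) by $\theta^2$ and (5.6) by $\theta^4$, and let $m\to\infty$. The right-hand sides tend to $0$ in probability. Therefore
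$$\operatorname{st}\frac{W(x,\tau)}{W(y,\tau)}=\frac{(F_\tau'')^2\,G_\tau^{(4)}}{F_\tau^{(4)}\,(G_\tau'')^2}\longrightarrow1\quad\text{in probability}.$$
The law of the left-hand side does not depend on $m$, so it equals $1$ almost surely. This is alternative (i), and the proof of Theorem 3.2 is complete. ∎
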